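\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ss}{\mathrm{S}}
\newcommand{\Qq}{\mathrm{Q}}
\newcommand{\wt}{\widetilde}
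\newcommand{\er}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Branching laws for inner forms of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\D$ be a $p$-adic division algebra of index $e$. We give a condition on Langlands parameters that holds whenever an irreducible representation of $\GL_{n-p}(\D)$ is a quotient of an irreducible representation of $\GL_n(\D)$. We prove that it is also sufficient for a class that contains all unitary representations. This formulates and proves the non-tempered Gan--Gross--Prasad conjecture for every inner form of $\GL_n$ and in every corank. We also compute the multiplicities for the subgroup $\GL_{n-1}(\D)\times\GL_1(\D)$ in the generic case, prove that the higher extension groups then vanish, and establish an identity expected by Raghuram.
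\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Restriction and branching}
A branching law for a pair of $\ell$-groups $H\subset G$ describes the spaces $\Hom_H(\pi,\pi')$ for irreducible smooth representations $\pi$ of $G$ and $\pi'$ of $H$. The theory of periods is the case in which $\pi'$ is a character. In general, one would like to know:
\begin{enumerate}[label=\textup{(\roman*)}]
\item what the nonvanishing of this space means for the two Langlands parameters;
\item how large the space is;
\item whether the groups $\Ext^i_H(\pi,\pi')$ vanish for $i>0$.
\end{enumerate}

\subsection{The problem}
Throughout, $\F$ is a non-Archimedean local field of characteristic zero, $\D$ is a division algebra with centre $\F$ and dimension $e^2$, $G_n=\GL_n(\D)$, and $\nu=|\Nrd|_\F$. We embed $G_{n-p}$ in the upper left corner of $G_n$ and study restriction to this subgroup. For $p=1$ we also keep track of the commuting action of $G_1=\D^\times$.

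For $\D=\F$ and $p=1$, this is the local Gan--Gross--Prasad problem for general linear groups. The multiplicity is at most one \cite{AGRS10}, and it is one for generic representations \cite{JPSS83}. For these, Prasad \cite{Pra18} conjectured that the higher extension groups vanish. Chan and Savin \cite{CS21} proved this, and Chan \cite{Cha23} extended it to standard modules. For representations of Arthur type, Gan, Gross and Prasad \cite{GGP20} conjectured that the multiplicity is nonzero exactly when the two Arthur parameters are \emph{relevant}. Gurevich \cite{Gur22} proved necessity and Chan \cite{Cha22a} proved the whole conjecture. Chan \cite{Cha22b} later gave a criterion, in terms of derivatives, for all irreducible representations. In higher corank, Venkatesh \cite{Ven05} determined the effect of unitary restriction on the Arthur $\mathrm{SL}_2$.

For $e\ge2$, multiplicity one fails, and the results known to us are of two kinds. Prasad and Raghuram \cite{PR00,Rag07} studied the case $n=2$. For general $n$, the representations whose restriction to $G_1\times G_{n-1}$ has a character $\nu^x\otimes\nu^y$ as a quotient were classified by Sharma \cite{Sha26}; see also \cite{DSV27,DS26,CH26} for quaternion algebras. Sharma's article is our starting point. We replace the character by an arbitrary irreducible representation, and we allow any corank.

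\subsection{The main results}
By a discrete series we mean an essentially square-integrable irreducible representation $\delta$ of some $G_r$ with $r\ge1$. Let $s_\delta$ be the reducibility integer of its supercuspidal support (\S\ref{ss:strings}). It divides $e$, and we put
$$\nu_\delta=\nu^{s_\delta},\qquad m_\delta=e/s_\delta .$$
For instance, let $\D$ be quaternion and $\delta\in\Irr(\D^\times)$. Then $m_\delta=1$ if $\delta$ is a character, and $m_\delta=2$ otherwise.

For $\pi\in\Irr(G_n)$, let $f_\pi(\delta)$ be the multiplicity of $\delta$ in the Langlands data of $\pi$. The Langlands parameter of $\pi$ is then $\varphi_\pi=\bigoplus_\delta f_\pi(\delta)\varphi_\delta$. A \emph{string} is a set of the form $I=\{\delta,\nu_\delta\delta,\dots,\nu_\delta^{b-1}\delta\}$. We write $I_p(\delta)$ for the string that begins at $\nu^{-pe/2}\delta$ and ends at $\nu^{pe/2}\delta$; it has $pm_\delta+1$ elements.

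\begin{definition}\label{def:relevant}
Put $f\er p(\delta)=\min\{f(\eta):\eta\in I_p(\delta)\}$. Two irreducible representations $\pi$ and $\pi'$ are \emph{$p$-relevant} if
$$f_\pi\er p(\delta)\le f_{\pi'}(\delta)\quad\text{and}\quad f_{\pi'}\er p(\delta)\le f_\pi(\delta)\qquad\text{for every discrete series }\delta .$$
\end{definition}

The irreducible representation whose Langlands data form a string $I$ is a twist of a Speh representation; we denote it by $\Sp(I)$. Two strings are \emph{linked} if their union is a string different from both. An irreducible representation is \emph{of Speh type} if it is a product $\Sp(I_1)\times\dots\times\Sp(I_t)$ with pairwise unlinked strings, and \emph{generic} if it is a product of discrete series. Characters, generic representations and all irreducible unitary representations are of Speh type; see \S\ref{ss:strings}.

\begin{mainthm}[The branching law]\label{thm:A}
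Let $1\le p\le n$, $\pi\in\Irr(G_n)$ and $\pi'\in\Irr(G_{n-p})$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(Necessity.)} If $\Hom_{G_{n-p}}(\pi,\pi')\ne0$, then $\pi$ and $\pi'$ are $p$-relevant.
\item \textup{(Sufficiency.)} If $\pi$ and $\pi'$ are $p$-relevant and of Speh type, then $\Hom_{G_{n-p}}(\pi,\pi')\ne0$.
\end{enumerate}
In particular, for unitary $\pi$ and $\pi'$, the space $\Hom_{G_{n-p}}(\pi,\pi')$ is nonzero if and only if $\pi$ and $\pi'$ are $p$-relevant.
\end{mainthm}

We turn to multiplicities. Let $N_n$ be the upper unitriangular subgroup of $G_n$, fix a nontrivial character $\psi_\F$ of $\F$, and put $\psi(u)=\psi_\F(\Trd\sum_iu_{i,i+1})$. The space of coinvariants $\Wh(\pi)=\pi_{N_n,\psi}$ is a representation of $\D^\times$, which acts through the matrices $tI_n$. It is finite-dimensional if $\pi$ has finite length. We call $\pi$ \emph{nondegenerate} if $\Wh(\pi)\neq0$. Generic representations are nondegenerate, but for $e\ge2$ they are not the only ones (Proposition~\ref{prop:whittaker}).

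\begin{mainthm}[Multiplicities]\label{thm:B}
Let $\pi\in\Irr(G_n)$ and $\pi'\in\Irr(G_{n-1})$. Assume that one of them is generic, and that the other is nondegenerate and of Speh type.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\sigma\in\Irr(\D^\times)$,
$$\Hom_{G_{n-1}\times G_1}(\pi,\pi'\otimes\sigma)\simeq\Hom_{\D^\times}\big(\Wh(\pi)\otimes\Wh(\wt\pi'),\sigma\big).$$
Moreover, $\dim\Hom_{G_{n-1}}(\pi,\pi')=\dim\Wh(\pi)\cdot\dim\Wh(\wt\pi')$.
\item $\Ext^i_{G_{n-1}}(\pi,\pi')=0$ for all $i>0$.
\end{enumerate}
Both assertions also hold when $\pi$ and $\wt\pi'$ are arbitrary standard modules.
\end{mainthm}

An Arthur parameter for $G_n$ is a sum $\Psi=\bigoplus_i\varphi_{\delta_i}\boxtimes S_{k_i}$ of dimension $en$. Here the $\delta_i$ are unitary discrete series of groups $G_{r_i}$, and $S_k$ is the irreducible $k$-dimensional representation of $\mathrm{SL}_2(\C)$. We set $S_k=0$ for $k\le0$. Let $\pi_\Psi$ be the representation whose Langlands data are the $\nu^j\delta_i$ with $j=\frac{1-k_i}2,\frac{3-k_i}2,\dots,\frac{k_i-1}2$.

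\begin{maincor}\label{cor:C}
Let $\Psi$ and $\Psi'$ be Arthur parameters for $G_n$ and $G_{n-p}$. Then $\Hom_{G_{n-p}}(\pi_\Psi,\pi_{\Psi'})\ne0$ if and only if one can write
$$\Psi=\bigoplus_i\varphi_{\delta_i}\boxtimes S_{k_i},\qquad\Psi'=\bigoplus_i\varphi_{\delta_i}\boxtimes S_{k'_i},$$
with integers $k_i,k_i'$ such that $k_i-k_i'\in\{-pe,-pe+2,\dots,pe\}$ for all $i$.
\end{maincor}

For $e=p=1$ this is the conjecture of \cite{GGP20}. The next corollary has two parts. Raghuram \cite[Theorem~1.1]{Rag07} proved the identity in the first part under hypotheses on the Jacquet module of $\pi$, and he expected it in general. The case $\tau_1\otimes\tau_2=\nu^x\otimes\nu^{-x}$ is \cite[Theorem~B(i)]{Sha26}.

\begin{maincor}\label{cor:D}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every infinite-dimensional $\pi\in\Irr(G_2)$ and all $\tau_1,\tau_2\in\Irr(\D^\times)$,
$$\dim\Hom_{\D^\times\times\D^\times}(\pi,\tau_1\otimes\tau_2)=\dim\Hom_{\D^\times}(\Wh(\pi),\tau_1\otimes\tau_2).$$
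\item If the supercuspidal supports of $\pi\in\Irr(G_n)$ and $\pi'\in\Irr(G_{n-1})$ consist of characters of $\D^\times$, then $\dim\Hom_{G_{n-1}}(\pi,\pi')\le1$.
\end{enumerate}
\end{maincor}

\begin{remark}
Let $n\ge3$ and $p=1$, and let $\pi'=\chi$ be a character. The second inequality of Definition~\ref{def:relevant} says that $\varphi_\pi=\varphi_\chi\oplus\varphi_\tau$, where now $\chi$ is viewed on $G_{n-2}$ and $\tau\in\Irr(G_2)$. The first then says that $\tau$ is either infinite-dimensional or one of the characters $\chi\nu^{\pm e(n-2)/2}$. This accounts for the shape of the parameters in \cite[Theorem~A(iii)]{Sha26}, including the two exceptional ones.
\end{remark}

\begin{remark}
Theorem~\ref{thm:A}(ii) is false without a hypothesis on the representations. For $\D=\F$, the non-generic representation of $G_3$ with Langlands data $\{\nu^{3/2}\St_2,\one_1\}$ is $1$-relevant to every supercuspidal representation of $G_2$, and it has no such quotient. We do not obtain a necessary and sufficient condition for all irreducible pairs. Nor do we compute the multiplicities for all unitary pairs.
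\end{remark}

\subsection{Method}
We place restriction in a family of exact functors $\cR_b$ from representations of $G_a$ to representations of $G_b$, for all $a$ and $b$. These are the analogues over $\D$ of the Bessel and Fourier--Jacobi models of \cite{GGP12,Cha22a}. Following \cite[\S4.13]{BZ77}, we filter $\cR_b(\sigma\times\pi)$ by the derivatives of $\sigma$ alone. A factor $\sigma$ with extreme exponents can then be removed, at the cost of a tensor factor $\Wh(\sigma)$. Removing factors in this way is an idea of \cite{MW12,CS21,Cha23}, and it gives Theorem~\ref{thm:B}.

The main difference from the split case is that $\Sp(I)$ stays nondegenerate until $I$ has more than $m_\delta$ elements, so it has many more derivatives. To prove Theorem~\ref{thm:A}(i), we show that nonvanishing survives when the two Langlands parameters are truncated to windows of different widths. We keep a single exponent $c$ in one parameter, and the exponents in $[c-\frac{pe}2,c+\frac{pe}2]$ in the other. The equality case of Casselman's inequalities then gives the result.

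For Theorem~\ref{thm:A}(ii), we pair the strings of $\pi$ with those of $\pi'$, construct a homomorphism when the pairs are twisted into general position, and take a leading term. No anti-involution of $G_n$ is needed, because the symmetry between left and right comes from the opposite algebra.

\subsection{Organization}
Section~\ref{sec:prelim} states the results that we quote. The functors $\cR_b$ are studied in Section~\ref{sec:functors}. Section~\ref{sec:mult} proves Theorem~\ref{thm:B} and Corollary~\ref{cor:D}. The two parts of Theorem~\ref{thm:A} are proved in Sections~\ref{sec:nec} and~\ref{sec:suff}, and Corollary~\ref{cor:C} in Section~\ref{sec:arthur}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Representations}
Representations are smooth and complex, but need not have finite length. We write $\wt X$ for the contragredient, $X_G$ for coinvariants, and $\one_0$ for the trivial representation of the trivial group $G_0$. A representation of $G_n$ is said to have \emph{rank} $n$. Parabolic induction $\times$ and the Jacquet functors $r_{(j,n-j)}$ are normalized, and taken with respect to the block upper triangular subgroups $P_{(j,n-j)}$.

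Compact induction $\ind_S^G$ is also normalized: it includes the factor $\delta_S^{1/2}\delta_G^{-1/2}$, where $\delta_S=|\det\mathrm{Ad}_{\mathrm{Lie}\,S}|_\F$. It is transitive. For $G=G_n$ we have
\begin{equation}\label{eq:frob}
(\ind_S^G\rho\otimes X)_G\simeq(\rho\otimes X\otimes\delta_S^{-1/2})_S,\qquad\Ext^i_G(X,\wt X')\simeq H_i(G,X\otimes X')^*,
\end{equation}
where $H_i$ denotes the derived functors of coinvariants. For the geometric lemma, second adjointness and the Bernstein centre, see \cite{BZ77,Ren10}.

\subsection{Segments and strings}\label{ss:strings}
The following facts can be found in \cite{DKV84,Tad90,LM16}. For each supercuspidal $\rho$, there is a positive divisor $s_\rho$ of $e$ such that $\rho\times\nu^x\rho$, with $x\in\R$, is reducible exactly for $x=\pm s_\rho$. Put $\nu_\rho=\nu^{s_\rho}$. The product $\nu_\rho^a\rho\times\nu_\rho^{a+1}\rho\times\dots\times\nu_\rho^b\rho$ has a unique irreducible subrepresentation $\Ss([a,b]_\rho)$ and a unique irreducible quotient $\Qq([a,b]_\rho)$. Their nonzero Jacquet modules for maximal parabolic subgroups are, respectively,
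\begin{equation}\label{eq:jacquet}
\Ss([a,c]_\rho)\otimes\Ss([c+1,b]_\rho)\qquad\text{and}\qquad\Qq([c+1,b]_\rho)\otimes\Qq([a,c]_\rho).
\end{equation}
The discrete series are the representations $\delta=\Qq([a,b]_\rho)$. We put $s_\delta=s_\rho$ and call $\nu_\rho^b\rho$ the \emph{end} of $\delta$.

If $\rho$ is irreducible of positive rank, its \emph{exponent} $\ex(\rho)$ is the real number $x$ for which $\nu^{-x}\rho$ has unitary central character. We identify a finite multiset of discrete series with its multiplicity function $f$, and we write $1_I$ for the function attached to a set $I$. The standard module $\lambda(f)$ is the product of the members of $f$ in order of non-increasing exponent. Its unique irreducible quotient is denoted by $\Qq(f)$. Thus $\pi=\Qq(f_\pi)$ and $\Sp(I)=\Qq(1_I)$. We allow the empty string, with $\Sp(\emptyset)=\one_0$. We shall use the following properties.
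\begin{enumerate}[label=(L\arabic*)]
\item The contragredient of $\Qq(f)$ is obtained by replacing each member of $f$ by its contragredient. If all members of $f$ have the same exponent, then $\lambda(f)$ is irreducible.
\item $\Qq(f_1+f_2)$ is always a constituent of $\Qq(f_1)\times\Qq(f_2)$ \cite[Proposition~2.3]{Tad90}. If every exponent in $f_1$ is at least every exponent in $f_2$, then it is a quotient of this product and a subrepresentation of $\Qq(f_2)\times\Qq(f_1)$.
\item Let $I$ be a string with $b$ elements, one of which is $\delta$. The Zelevinsky multisegment of $\Sp(I)$ consists of segments of length $b$ \cite{BR07}. Hence $\Sp(I)$ is a constituent of a product of representations $\Ss([1,b]_\rho)$ with $s_\rho=s_\delta$.
\item Call two irreducible representations \emph{separated} if no member of the supercuspidal support of one is a twist by $\nu^x$, $x\in\frac12\Z$, of a member of that of the other. The product of two separated representations is irreducible.
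\end{enumerate}

By \cite{Tad90,Sec09,BHLS10}, the irreducible unitary representations are the products of representations $u$ and $\nu_\delta^\alpha u\times\nu_\delta^{-\alpha}u$ with $0<\alpha<\frac12$, where $u=\Sp(I)$ for a string $I\ni\delta$ whose exponents are symmetric about $0$. The centres of two linked strings differ by at least $s_\delta$. Therefore every irreducible unitary representation is of Speh type. So is every generic representation, because $\delta\times\nu_\delta\delta$ is reducible.

\subsection{Exponents of Jacquet modules}
We say that $X$ \emph{has exponents in} $J\subseteq\R$ if $X$ is a subquotient of a product of discrete series whose exponents lie in $J$. The representation $\one_0$ has exponents in every $J$.

\begin{lemma}\label{lem:exponents}
Let $X$ be a subquotient of $\delta_1\times\dots\times\delta_t$, where $x\le\ex(\delta_i)\le y$ for all $i$. Let $\rho_1\otimes\rho_2$ be a constituent of a Jacquet module $r_{(j,n-j)}(X)$.
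\begin{enumerate}[label=\textup{(\roman*)}]
\item If $j>0$, then $\ex(\rho_1)\ge x$. If equality holds, then $\rho_1$ is the product of a subfamily of the $\delta_i$ of exponent $x$.
\item If $j<n$, then $\ex(\rho_2)\le y$. If equality holds, then $\rho_2$ is the product of a subfamily of the $\delta_i$ of exponent $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the geometric lemma, $\rho_1$ is a constituent of $\delta_1^+\times\dots\times\delta_t^+$, where $\delta_i^+$ is the first factor of a Jacquet module of $\delta_i$. By \eqref{eq:jacquet}, either $\delta_i^+=\one_0$, or $\delta_i^+=\delta_i$, or $\ex(\delta_i^+)>\ex(\delta_i)$. The exponent of $\rho_1$ is the mean of the $\ex(\delta_i^+)$, weighted by rank. Together with (L1), this gives (i). The proof of (ii) is the same.
\end{proof}

\begin{lemma}\label{lem:adjoint}
Let $\rho$ be irreducible of positive rank, let $X$ be smooth, and let $\pi'$ have finite length. If $\Ext^i(\rho\times X,\pi')\ne0$, then a Jacquet module of $\pi'$ has a constituent $\rho_1\otimes\rho_2$ such that $\rho_2$ and $\rho$ have the same supercuspidal support. If $i=0$, we can take $\rho_2=\rho$. The same holds for $X\times\rho$, with $\rho_1$ in place of $\rho_2$.
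\end{lemma}

\begin{proof}
By second adjointness, the group is $\Ext^i(X\otimes\rho,r(\pi'))$ for the appropriate Jacquet functor $r$. The action of the Bernstein centre of the second factor gives the first assertion. For $i=0$, take an irreducible quotient of the image of a nonzero map. The case of $X\times\rho$ is symmetric.
\end{proof}

\subsection{Three known results on characters}
For a discrete series $\delta_0$ of $\GL_d(\F)$, let $u(\delta_0,k)$ be the Langlands quotient of $\nu^{\frac{k-1}2}\delta_0\times\dots\times\nu^{\frac{1-k}2}\delta_0$.
\begin{enumerate}[label=(W\arabic*)]
\item For $\pi\in\Irr(G_n)$, the space $\Wh(\pi)$ is finite-dimensional. It is nonzero if and only if the largest nilpotent orbit of $M_n(\D)$ occurs in the local character expansion of $\pi$ \cite[I.16, I.17]{MW87}, \cite{Var14}.
\item The wave-front set of $u(\delta_0,k)$ is the closure of the orbit with $k$ Jordan blocks of size $d$ \cite[II.2]{MW87}. Hence, by \cite{How74}, its character near the identity is a linear combination of the characters of representations $\Ind_{P_\mu}\one$ in which the partition $\mu$ has a part of size at least $k$.
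\item Let $\rho$ be a supercuspidal representation of $G_r$, and put $s=s_\rho$. On corresponding regular semisimple classes, the character of $u(\JL(\rho),bs)$ agrees up to sign with that of the product of the representations $\nu^i\,\Ss([\frac{1-b}2,\frac{b-1}2]_\rho)$ for $i=\frac{1-s}2,\frac{3-s}2,\dots,\frac{s-1}2$ \cite{Tad06}, \cite[\S3]{Bad08}. This product is irreducible, since its factors lie on different cuspidal lines.
\end{enumerate}

\section{Functors between groups of arbitrary rank}\label{sec:functors}

\subsection{Definitions}\label{ss:def}
Let $A_n=G_n\ltimes V_n$ be the mirabolic subgroup of $G_{n+1}$, where $V_n\simeq\D^n$ is the last column. For $n\ge1$, the group $G_n$ is transitive on the nontrivial characters of $V_n$, and the stabilizer of $\psi|_{V_n}$ is $A_{n-1}$. Put
$$\Phi^+\tau=\ind_{A_{n-1}V_n}^{A_n}(\tau\otimes\psi),\qquad\Phi^-\tau=\nu^{-e/2}\tau_{V_n,\psi},$$
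for representations $\tau$ of $A_{n-1}$ and of $A_n$, respectively. These functors are exact. We have $\Phi^-\Phi^+=\mathrm{id}$ and an exact sequence
\begin{equation}\label{eq:BZ}
0\to\Phi^+\Phi^-\tau\to\tau\to\tau_{V_n}\to0.
\end{equation}
See \cite[\S5]{BZ76} and, for inner forms, \cite[Appendix~B]{ALMSY24}. We write $\Phi^j=(\Phi^+)^j$ and $\Phi^{-j}=(\Phi^-)^j$ for $j\ge0$, and we let $\Phi^-$ be zero on representations of $A_0$.

For a representation $\pi$ of $G_a$ and $b\ge0$, put
$$\widehat\pi=\ind_{G_a}^{A_a}\pi,\qquad\cR_b\pi=(\Phi^{b-a}\widehat\pi)|_{G_b}.$$
We set $\cR_b=0$ for $b<0$. The Fourier transform on $V_a$ gives $\widehat\pi_{V_a}=\nu^{e/2}\pi$ and $\Phi^-\widehat\pi=\pi|_{A_{a-1}}$. For $a>b$, let $Y_{a,b}\subseteq N_a$ be the unipotent radical of $P_{(b+1,1,\dots,1)}$. Unwinding the definitions, we get
\begin{equation}\label{eq:explicit}
\cR_b\pi=\begin{cases}
\nu^{-(a-b-1)e/2}\,\pi_{Y_{a,b},\psi}&\text{if }b<a,\\
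\nu^{-e/2}\,\pi\otimes C_c^\infty(\D^a)&\text{if }b=a,\\
\ind_{G_aY_{b,a}}^{G_b}(\pi\otimes\psi)&\text{if }b>a.
\end{cases}
\end{equation}
In particular, $\cR_{a-1}\pi=\pi|_{G_{a-1}}$ and $\cR_0\pi=\Wh(\pi)$. For $\pi'$ of finite length and rank $b$, we put
$$B_i(\pi,\pi')=H_i(G_b,\cR_b\pi\otimes\wt\pi'),\qquad\text{so that}\qquad B_i(\pi,\pi')^*\simeq\Ext^i_{G_b}(\cR_b\pi,\pi').$$

Entrywise conjugation by $t\in\D^\times$ preserves all the subgroups, characters and Haar measures used in this section. Our functors and isomorphisms therefore extend to representations of the semidirect products with $\D^\times$. We extend a given representation $\pi$ of $G_a$ by letting $t$ act as $\pi(tI_a)$. This is compatible with $\times$, since the modulus characters of parabolic subgroups are trivial on $tI_a$. In this way $B_0(\pi,\pi')$ becomes a representation of $\D^\times$. For $b=a-1$, the action is that of $\pi(\diag(I_b,t))$. Hence
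\begin{equation}\label{eq:levi}
\Hom_{G_{a-1}\times G_1}(\pi,\pi'\otimes\sigma)=\Hom_{\D^\times}(B_0(\pi,\pi'),\sigma)\qquad(\sigma\in\Irr(\D^\times)).
\end{equation}

\subsection{Two symmetries}

\begin{lemma}\label{lem:duality}
For smooth representations $X$ of $G_a$ and $X'$ of $G_b$, there are natural isomorphisms $H_i(G_b,\cR_bX\otimes X')\simeq H_i(G_a,X\otimes\cR_aX')$. In particular, $B_i(\pi,\pi')\simeq B_i(\wt\pi',\wt\pi)$ if $\pi$ and $\pi'$ have finite length.
\end{lemma}

\begin{proof}
Let $i=0$. The case $a=b$ is clear, and by symmetry we may assume that $a<b$. The assertion then follows from \eqref{eq:frob} and \eqref{eq:explicit}, because a diagonal matrix of signs centralizing $G_a$ conjugates $\psi^{-1}|_{Y_{b,a}}$ to $\psi|_{Y_{b,a}}$.

Both sides are homological $\delta$-functors of $X$. Let $X$ be projective. Then the right side vanishes for $i>0$. So does the left side, since the functor $X'\mapsto(\cR_bX\otimes X')_{G_b}=(X\otimes\cR_aX')_{G_a}$ is exact. The two $\delta$-functors are therefore isomorphic.
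\end{proof}

We shall use the standard exchange of roots (cf.~\cite{GRS11}) in the following form.

\begin{lemma}\label{lem:exchange}
Let $S=L\ltimes U$ with $U$ unipotent. Let $C\subseteq U$ be normal in $S$, and let $\psi$ be an $S$-invariant character of $C$. Suppose that $U/C=Z\oplus Z'$ for vector subgroups $Z$ and $Z'$ of $U$ which are put in duality by $\psi([z,z'])$. Extend $\psi$ trivially to $CZ$ and to $CZ'$, and suppose that $L$ preserves these two groups and their characters. Then, for every representation $\rho$ of $L$,
$$\ind_{LCZ}^S(\rho\otimes\psi)\simeq\ind_{LCZ'}^S(\rho\otimes\psi).$$
\end{lemma}

\begin{proof}
Restriction of functions identifies the two sides with $C_c^\infty(Z')\otimes\rho$ and $C_c^\infty(Z)\otimes\rho$. The map $\phi\mapsto\int_{Z'}\phi(z'\,\cdot)\,dz'$ is then a Fourier transform. It is $S$-equivariant, since the two normalizing factors differ by the modulus of $L$ on $Z'$.
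\end{proof}

The map $\theta(g)={}^tg^{-1}$ is an isomorphism from $\GL_n(\D)$ onto $\GL_n(\D^{\mathrm{op}})$. We write $\pi^\theta$ for the transport of $\pi$. Then $\nu^\theta=\nu^{-1}$ and $(\pi\times\sigma)^\theta\simeq\sigma^\theta\times\pi^\theta$.

\begin{lemma}\label{lem:mirror}
There is a natural isomorphism $(\cR_b\pi)^\theta\simeq\cR_b(\pi^\theta)$.
\end{lemma}

\begin{proof}
For $b=a$, use the Fourier transform on $\D^a$. Let $b>a$, and write the standard module of $G_b$ as the sum of that of $G_a$, say $W$, and of coordinate lines $\ell_0,\dots,\ell_l$. Let $N$ be the upper unitriangular group of $\ell_0\oplus\dots\oplus\ell_l$, and put
$$Y^j=N\cdot\Hom\Big(\bigoplus_{i>j}\ell_i,W\Big)\cdot\Hom\Big(W,\bigoplus_{i<j}\ell_i\Big)\qquad(0\le j\le l).$$
Extend $\psi$ from $N$ to $Y^j$, trivially on the last two factors. Then $Y^0=Y_{b,a}$. A signed permutation reversing the lines conjugates the image of $(Y^0,\psi)$ under $\theta$ to $(Y^l,\psi)$. We pass from $Y^j$ to $Y^{j+1}$ by Lemma~\ref{lem:exchange}, with $L=G_a$, $C=Y^j\cap Y^{j+1}$, $Z=\Hom(\ell_{j+1},W)$ and $Z'=\Hom(W,\ell_j)$. This proves the case $b>a$.

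The case $b<a$ follows from it, because Lemma~\ref{lem:duality} with $X'=C_c^\infty(G_b)$ gives $\cR_b\pi=(\pi\otimes\cR_aC_c^\infty(G_b))_{G_a}$.
\end{proof}

\subsection{The filtration attached to one factor}
Let $\sigma$ be a representation of $G_r$, and let $0\le k\le r$. We define $\sigma^{[k]}$ by applying $\Wh$ to the second factor of $r_{(r-k,k)}(\sigma)$ and twisting by $\nu^{e/2}$. We define ${}^{[k]}\sigma$ by applying $\Wh$ to the first factor of $r_{(k,r-k)}(\sigma)$ and twisting by $\nu^{-e/2}$. These are exact functors to representations of $G_{r-k}$, and they preserve finite length by (W1). For $k=r$, both give $\Wh(\sigma)$.

\begin{proposition}\label{prop:filtration}
Let $\sigma$ and $\pi$ be smooth representations of $G_r$ and $G_a$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a filtration $\cR_b(\sigma\times\pi)=F_0\supseteq F_1\supseteq\dots\supseteq F_{r+1}=0$ with
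$$F_k/F_{k+1}\simeq\sigma^{[k]}\times\cR_{b-r+k}\pi .$$
\item Likewise, $\cR_b(\pi\times\sigma)$ has a filtration with layers $\cR_{b-r+k}\pi\times{}^{[k]}\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho$ be a representation of $G_r$. Define representations of $A_{r+a}$ by
$$\rho\times\tau=\ind_{P_{(r,a)}V_{r+a}}^{A_{r+a}}(\rho\otimes\tau),\qquad\tau*\pi=\ind_{P_{(r,a)}V_r}^{A_{r+a}}(\tau\otimes\pi).$$
In the first formula, $\tau$ is a representation of $A_a$, and $V_{r+a}$ acts through its last $a$ coordinates. In the second, $\tau$ is a representation of $A_r$, and $V_r\subseteq V_{r+a}$ consists of the first $r$ coordinates. Transitivity of induction gives
\begin{equation}\label{eq:stages}
\widehat{\sigma\times\pi}=\widehat\sigma*\pi,\qquad\rho*\pi=\rho\times\widehat\pi,\qquad\Phi^+(\rho\times\tau)=\rho\times\Phi^+\tau,
\end{equation}
where in the middle formula $V_r$ acts trivially on $\rho$.

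We also have $\Phi^-(\rho\times\tau)=\rho\times\Phi^-\tau$. To see this, apply $\rho\times(\cdot)$ and then $\Phi^-$ to \eqref{eq:BZ}, and note that $V_{r+a}$ acts trivially on $\rho\times\tau_{V_a}$.

Next we claim that
\begin{equation}\label{eq:exchange}
(\Phi^+\tau)*\pi\simeq\Phi^+(\tau*\pi).
\end{equation}
Consider the group $S$ of matrices
$$\begin{pmatrix}g&v&*&*\\0&1&y&z\\0&0&h&x\\0&0&0&1\end{pmatrix}$$
with blocks of sizes $(r,1,a,1)$. The left side of \eqref{eq:exchange} is induced from the representation $\tau\left(\begin{smallmatrix}g&v\\0&1\end{smallmatrix}\right)\otimes\pi(h)\,\psi_\F(\Trd z)$ of the subgroup $x=0$. After the two middle blocks are interchanged, the right side is induced from the representation of the subgroup $y=0$ given by the same formula. So \eqref{eq:exchange} follows from Lemma~\ref{lem:exchange} with $L=A_r\times G_a$.

The coinvariants of $\Phi^{-k}\widehat\sigma$ under $V_{r-k}$ are $\sigma^{[k]}$. By \eqref{eq:BZ}, the representation $\widehat\sigma$ thus has a decreasing filtration with layers $\Phi^k\sigma^{[k]}$, $0\le k\le r$. By \eqref{eq:stages} and \eqref{eq:exchange}, $\widehat{\sigma\times\pi}$ has one with layers $\Phi^k(\sigma^{[k]}\times\widehat\pi)$. The functor $\Phi^{b-r-a}$ turns these into $\sigma^{[k]}\times\Phi^{b-r+k-a}\widehat\pi$. Restricting to $G_b$, we obtain (i). Part (ii) follows from (i) for $\D^{\mathrm{op}}$ and Lemma~\ref{lem:mirror}.
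\end{proof}

\begin{corollary}\label{cor:leibniz}
We have $\Wh(\sigma\times\pi)\simeq\Wh(\sigma)\otimes\Wh(\pi)$. Moreover, $(\sigma\times\pi)^{[k]}$ has a filtration with layers $\sigma^{[i]}\times\pi^{[k-i]}$.
\end{corollary}

\begin{proof}
The first assertion is the case $b=0$. The second follows from the first and the geometric lemma.
\end{proof}

\begin{corollary}\label{cor:removal}
Let $\sigma$, $\pi$ and $\pi'$ have finite length, and let $x\in\R$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that $\sigma$ has exponents in $[x,\infty)$ and $\pi'$ has exponents in $(-\infty,x+\frac e2)$, or that $\sigma$ and $\pi'$ are irreducible and separated. Then $B_i(\sigma\times\pi,\pi')\simeq\Wh(\sigma)\otimes B_i(\pi,\pi')$ for all $i$.
\item Suppose that $\sigma$ has exponents in $(-\infty,x]$ and $\pi'$ has exponents in $(x-\frac e2,\infty)$. Then $B_i(\pi\times\sigma,\pi')\simeq\Wh(\sigma)\otimes B_i(\pi,\pi')$ for all $i$.
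\end{enumerate}
For $i=0$, these are isomorphisms of representations of $\D^\times$.
\end{corollary}

\begin{proof}
Let $\rho$ be a constituent of $\sigma^{[k]}$ with $k<r$. Under the first hypothesis of (i), Lemma~\ref{lem:exponents} gives $\ex(\rho)\ge x+\frac e2$, whereas the second factors in the Jacquet modules of $\pi'$ have smaller exponent. Under the second hypothesis, the supercuspidal supports of $\rho$ and $\pi'$ are disjoint. In both cases, Lemma~\ref{lem:adjoint} shows that the layers with $k<r$ contribute nothing in any degree. The remaining layer is $\Wh(\sigma)\otimes\cR_b\pi$. Part (ii) is proved in the same way from Proposition~\ref{prop:filtration}(ii). Equivariance was explained in \S\ref{ss:def}.
\end{proof}

\section{Whittaker spaces and multiplicities}\label{sec:mult}

\subsection{Nondegenerate Speh representations}
The following lemma is our basic way of producing homomorphisms.

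\begin{lemma}\label{lem:extend}
Let a string $I$ be the disjoint union of a lower part $I^-$ and an upper part $I^+$, either of which may be empty. Assume that $\Sp(I^+)$ is nondegenerate. Let $Y$ be a quotient of $\cR_c\pi$, and let $\pi'$ be an irreducible quotient of $\nu^{e/2}\Sp(I^-)\times Y$. Assume that, for each $\delta\in I^+$, the end of $\nu^{e/2}\delta$ is not in the supercuspidal support of $\pi'$. Then $B_0(\Sp(I)\times\pi,\pi')\ne0$.
\end{lemma}

\begin{proof}
Let $k$ and $b$ be the ranks of $\Sp(I^+)$ and $\pi'$, and filter $\cR_b(\Sp(I)\times\pi)$ as in Proposition~\ref{prop:filtration}(i). By (L2) and Frobenius reciprocity, $\Sp(I^-)\otimes\Sp(I^+)$ is a quotient of a Jacquet module of $\Sp(I)$. Hence $\Sp(I)^{[k]}$ maps onto $\nu^{e/2}\Sp(I^-)$, and $F_k$ maps onto $\pi'$.

Let $j<k$, and let $\rho$ be a constituent of $\Sp(I)^{[j]}$. Then $\nu^{-e/2}\rho$ is a constituent of a product of first factors of Jacquet modules of the members of $I$. Its rank exceeds that of $\Sp(I^-)$, so some $\delta\in I^+$ contributes a factor of positive rank. By \eqref{eq:jacquet}, the support of $\rho$ contains the end of $\nu^{e/2}\delta$. Lemma~\ref{lem:adjoint} now gives $\Ext^1(F_0/F_k,\pi')=0$. So the map $F_k\to\pi'$ extends to $F_0$.
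\end{proof}

The vanishing half of the next proposition rests on a comparison of germs, as in \cite{Pra00,Cai23}.

\begin{proposition}\label{prop:whittaker}
Let $I$ be a string with lowest element $\delta$. Then $\Sp(I)$ is nondegenerate if and only if $|I|\le m_\delta$.
\end{proposition}

\begin{proof}
Let $|I|\le m_\delta$, and argue by induction on $|I|$. Apply Lemma~\ref{lem:extend} with $I^-=\{\delta\}$, $\pi=Y=\one_0$ and $\pi'=\nu^{e/2}\delta$. It gives $B_0(\Sp(I),\pi')\ne0$. The largest exponent in $I$ is less than $\ex(\delta)+e=\ex(\pi')+\frac e2$. By Corollary~\ref{cor:removal}(ii), this nonzero space is $\Wh(\Sp(I))\otimes B_0(\one_0,\pi')$. Hence $\Wh(\Sp(I))\ne0$.

Now let $b=|I|>m_\delta$. By (L3) and Corollary~\ref{cor:leibniz}, it is enough to show that $\Wh(\Ss([1,b]_\rho))=0$ whenever $bs_\rho>e$. Equivalently, we must show that the product $X$ in (W3) is degenerate. The character of $\Ind_{P_\mu}\one$ transfers to zero unless $e$ divides every part of $\mu$. In that case it transfers, up to sign, to the character of $\Ind_{P_{\mu/e}}\one$. The partitions in (W2) have a part of size at least $bs_\rho>e$, so $P_{\mu/e}$ is not a minimal parabolic subgroup. Thus the local character expansion of $X$ involves only Richardson orbits of non-minimal parabolic subgroups, and $\Wh(X)=0$ by (W1).
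\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{proposition}\label{prop:standard}
Let $\pi=\Sp(I_1)\times\dots\times\Sp(I_t)$, where each factor is nondegenerate and the largest exponents of $I_1,\dots,I_t$ are non-increasing. Let $\pi'=\delta_u\times\dots\times\delta_1$ with $\ex(\delta_1)\ge\dots\ge\ex(\delta_u)$. Then $B_0(\pi,\pi')\simeq\Wh(\pi)\otimes\Wh(\wt\pi')$ as representations of $\D^\times$, and $B_i(\pi,\pi')=0$ for $i>0$.
\end{proposition}

\begin{proof}
We use induction on $t+u$, the case $t=u=0$ being trivial. If $t>0$, let $x\le y$ be the extreme exponents in $I_1$. Proposition~\ref{prop:whittaker} gives $y-x<e$.

Suppose that $t>0$, and that $u=0$ or $\ex(\delta_1)<x+\frac e2$. Then Corollary~\ref{cor:removal}(i) removes $\Sp(I_1)$ from $\pi$ and produces the factor $\Wh(\Sp(I_1))$.

Otherwise $u>0$, and either $t=0$ or $\ex(\delta_1)\ge x+\frac e2>y-\frac e2$. So $\wt\pi$ has exponents in $(\ex(\wt\delta_1)-\frac e2,\infty)$. By Lemma~\ref{lem:duality} we may work with $B_i(\wt\pi',\wt\pi)$. Corollary~\ref{cor:removal}(ii) then removes $\wt\delta_1$ from $\wt\pi'$ and produces the factor $\Wh(\wt\delta_1)$.

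In both cases we conclude by the induction hypothesis and Corollary~\ref{cor:leibniz}.
\end{proof}

The factors of an irreducible product may be taken in any order. So the proposition applies when $\pi'$ is generic and $\pi$ is nondegenerate of Speh type. It also applies when $\pi$ and $\wt\pi'$ are standard modules. If $\pi$ is generic and $\pi'$ is nondegenerate of Speh type, we apply it to $(\wt\pi',\wt\pi)$ and use Lemma~\ref{lem:duality}; note that $\wt\pi'$ is nondegenerate by Proposition~\ref{prop:whittaker}. Theorem~\ref{thm:B} now follows from \eqref{eq:levi}. \qed

\subsection{Proof of Corollary~\ref{cor:D}}
An irreducible representation $\pi$ of $G_2$ is generic or of the form $\Sp(I)$, so it is of Speh type. If $\Wh(\pi)=0$, then $N_2$ acts trivially by \eqref{eq:BZ}. So does the normal subgroup generated by $N_2$, which is the commutator subgroup of $G_2$, and $\pi$ is a character. Part (i) therefore follows from Theorem~\ref{thm:B} with $\pi'=\tau_1$ and $\sigma=\tau_2$.

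For (ii), let $\lambda$ and $\lambda'$ be the standard modules of $\pi$ and $\wt\pi'$. Then $B_0(\pi,\pi')$ is a quotient of $B_0(\lambda,\wt\lambda')=\Wh(\lambda)\otimes\Wh(\lambda')$. Both $\lambda$ and $\lambda'$ are subquotients of products of characters of $\D^\times$. By Corollary~\ref{cor:leibniz}, this space has dimension at most one. \qed

\section{Necessity of relevance}\label{sec:nec}

Fix $p\ge1$ and put $w=pe/2$. For irreducible $\pi$ and $\pi'$ of any ranks, we write $\pi\rightsquigarrow\pi'$ if $\pi'$ is a quotient of $\cR_{b_p}\cdots\cR_{b_1}\pi$ for some integers $b_1,\dots,b_p$. This holds under the hypothesis of Theorem~\ref{thm:A}(i). Applying Lemma~\ref{lem:duality} $p$ times, we obtain
\begin{equation}\label{eq:symmetric}
\pi\rightsquigarrow\pi'\iff\wt\pi'\rightsquigarrow\wt\pi .
\end{equation}

\subsection{Iterated derivatives}
A \emph{$p$-fold derivative} of $\sigma$ is a constituent of some $\sigma^{[k_1]\cdots[k_p]}$; it may be $\one_0$. By transitivity of the Jacquet functors, it has the form $\nu^w\rho_1$, where $\rho_1\otimes\rho_2$ is a constituent of a Jacquet module of $\sigma$.

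\begin{lemma}\label{lem:alternative}
Let $\pi\rightsquigarrow\pi'$, and let $\pi$ be a quotient of $\sigma\times\pi_1$ with $\sigma$ and $\pi_1$ irreducible. Then $\sigma$ has a $p$-fold derivative $\rho$ satisfying one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\rho=\one_0$ and $\pi_1\rightsquigarrow\pi'$;
\item $\rho$ has positive rank and is the second factor of a constituent of a Jacquet module of $\pi'$.
\end{enumerate}
If instead $\pi$ is a quotient of $\pi_1\times\sigma$, the same holds with the functors ${}^{[k]}(\cdot)$ and with the first factor in \textup{(b)}.
\end{lemma}

\begin{proof}
By $p$ applications of Proposition~\ref{prop:filtration}(i), the representation $\cR_{b_p}\cdots\cR_{b_1}(\sigma\times\pi_1)$ has a finite filtration with layers $\rho\times\cR_{c_p}\cdots\cR_{c_1}\pi_1$, where $\rho$ is a $p$-fold derivative of $\sigma$. Some layer maps onto $\pi'$. If $\rho=\one_0$ we get (a), and otherwise Lemma~\ref{lem:adjoint} gives (b). For the last assertion, use Proposition~\ref{prop:filtration}(ii).
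\end{proof}

\begin{lemma}\label{lem:long}
Every $p$-fold derivative of $\Sp(I_p(\delta))$ has positive rank.
\end{lemma}

\begin{proof}
By (L3) and Corollary~\ref{cor:leibniz}, it suffices to prove this for $\Ss([1,pm_\delta+1]_\rho)$ with $s_\rho=s_\delta$. By \eqref{eq:jacquet} and Proposition~\ref{prop:whittaker}, each nonzero derivative shortens the segment by at most $m_\delta$.
\end{proof}

\subsection{Truncation of Langlands parameters}
For $J\subseteq\R$, let $f|_J$ be the part of the multiset $f$ with exponents in $J$. Let $x_+(f)$ and $x_-(f)$ be the largest and the smallest exponent in $f$, with $x_\pm(0)=\mp\infty$.

\begin{proposition}\label{prop:truncation}
If $\Qq(f)\rightsquigarrow\Qq(f')$, then $\Qq(f|_{[c-w,c+w]})\rightsquigarrow\Qq(f'|_{\{c\}})$ for every $c\in\R$.
\end{proposition}

\begin{proof}
We first show that the relation is preserved by each of the following moves.
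\begin{enumerate}
\item If $x_+(f)+w>x_+(f')$, delete from $f$ a member of largest exponent.
\item If $x_-(f)-w<x_-(f')$, delete from $f$ a member of smallest exponent.
\item Apply (1) or (2) with the roles of $f$ and $f'$ interchanged.
\end{enumerate}
Let $\delta$ be the deleted member and $g$ the rest of $f$. In (1), $\Qq(f)$ is a quotient of $\delta\times\Qq(g)$ by (L2). Case (b) of Lemma~\ref{lem:alternative} would give $x_+(f)+w\le\ex(\rho)\le x_+(f')$ by Lemma~\ref{lem:exponents}. So case (a) holds. Move (2) is treated in the same way, using $\Qq(g)\times\delta$. The moves (3) follow from (1), (2) and \eqref{eq:symmetric}.

Suppose that $\max(x_+(f)-w,\,x_+(f'))>c$. If the maximum is attained by $x_+(f)-w$, then move (1) applies, and it deletes a member of $f$ of exponent greater than $c+w$. Otherwise, the corresponding move for $f'$ applies, and it deletes a member of $f'$ of exponent greater than $c$. After finitely many steps we reach $f|_{(-\infty,c+w]}$ and $f'|_{(-\infty,c]}$. The same procedure at the lower end completes the proof.
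\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}(i)}
Suppose that $\pi\rightsquigarrow\pi'$. By \eqref{eq:symmetric} and (L1), it is enough to prove the first inequality of Definition~\ref{def:relevant}. Fix $\delta$, and put $c=\ex(\delta)$, $I=I_p(\delta)$ and $d=f_\pi\er p(\delta)$. We may assume that $d\ge1$. Write
$$f=f_\pi|_{[c-w,c+w]}=d\cdot1_I+g,\qquad f'=f_{\pi'}|_{\{c\}}.$$
Proposition~\ref{prop:truncation} gives $\Qq(f)\rightsquigarrow\Qq(f')$. Let $\rho$ be the $p$-fold derivative provided by Lemma~\ref{lem:alternative} for $\sigma=\Qq(f)$ and $\pi_1=\one_0$.

By (L2), $\Qq(f)$ is a constituent of the product of $d$ copies of $\Sp(I)$ with $\Qq(g)$. By Corollary~\ref{cor:leibniz}, $\rho$ is then a constituent of
$$\rho_1\times\dots\times\rho_d\times\rho_0,$$
where $\rho_1,\dots,\rho_d$ are $p$-fold derivatives of $\Sp(I)$ and $\rho_0$ is one of $\Qq(g)$. By Lemma~\ref{lem:long}, the representations $\rho_1,\dots,\rho_d$ have positive rank. So we are in case (b), and $\ex(\rho)\le c$ by Lemma~\ref{lem:exponents}(ii).

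On the other hand, all exponents in $f$ are at least $c-w$. By Lemma~\ref{lem:exponents}(i), every $\rho_i$ of positive rank has exponent at least $c$. Hence all these exponents equal $c$, and the equality cases of Lemma~\ref{lem:exponents} apply. The only member of $I$ of exponent $c-w$ is $\nu^{-w}\delta$, so $\rho_1=\dots=\rho_d=\delta$. Moreover, $\rho_0$ is a product of discrete series of exponent $c$. The displayed product is thus irreducible by (L1), and $f_\rho(\delta)\ge d$.

Finally, the equality case of Lemma~\ref{lem:exponents}(ii) gives $f_\rho\le f'$. Therefore $d\le f_{\pi'}(\delta)$. \qed

\section{Sufficiency of relevance}\label{sec:suff}

\subsection{Pairing the strings}
For real $\alpha,\beta$ with $\beta-\alpha\in\Z$, let $[\alpha,\beta]_\delta$ be the string of the $\nu_\delta^j\delta$ with $j\in\alpha+\Z$ and $\alpha\le j\le\beta$. It is empty if $\beta<\alpha$.

\begin{definition}\label{def:close}
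Two strings are \emph{$p$-close} if they can be written as $[\alpha,\beta]_\delta$ and $[\alpha',\beta']_\delta$ with
$$\alpha-\alpha',\ \beta-\beta'\in\{-h,-h+1,\dots,h\},\qquad h=pm_\delta/2 .$$
\end{definition}

For $I=[\alpha,\beta]_\delta$, put $I\er p=\{\eta:I_p(\eta)\subseteq I\}=[\alpha+h,\beta-h]_\delta$. We call $I$ \emph{long} if $I\er p\ne\emptyset$, and \emph{short} otherwise. A short string is $p$-close to the empty string.

The next lemma is an elementary case of the stability of barcodes in persistent homology \cite{BL15}. We give a direct proof.

\begin{lemma}\label{lem:pairing}
Let $\pi$ and $\pi'$ be $p$-relevant and of Speh type. After empty strings are added, the strings of $\pi$ can be paired bijectively with those of $\pi'$ so that each pair is $p$-close.
\end{lemma}

\begin{proof}
For $j\ge1$, put $E_j=\{\delta:f_\pi(\delta)\ge j\}$, and call the maximal strings in $E_j$ its components. Since the strings of $\pi$ are pairwise unlinked, the maximal ones among them are the components of $E_1$. Removing one copy of each and repeating, we see that the strings of $\pi$ are the components of $E_1,E_2,\dots$. Define $E'_j$ from $\pi'$ in the same way, and fix $j$.

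If $I$ is a long component of $E_j$, relevance shows that $I\er p$ lies in a component $I'$ of $E_j'$. Join $I$ to $I'$. Do the same for the long components of $E'_j$. We claim that no component is joined to two others.

Suppose that $\delta\in I\er p\subseteq I'$ and that $I'$ is long. Then $\delta\in I_p(\eta)$ for some $\eta\in(I')\er p$, and so $\eta\in I_p(\delta)\subseteq I$. The component containing $(I')\er p$ is therefore $I$. Suppose instead that $I'$ is short and contains $\delta_1\in I_1\er p$ and $\delta_2\in I_2\er p$. Then $I_p(\delta_1)$ meets $I_p(\delta_2)$, so $I_1=I_2$. By symmetry, this proves the claim.

Let $I=[\alpha,\beta]_\delta$ be long and joined to $I'=[\alpha',\beta']_\delta$. Then $\alpha'\in\alpha+h+\Z$, $\alpha'\le\alpha+h$ and $\beta'\ge\beta-h$. If $I'$ is long, the same inequalities hold with $I$ and $I'$ interchanged. If $I'$ is short, then
$$\alpha'>\beta'-2h\ge\beta-3h\ge\alpha-h,$$
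and likewise $\beta'<\beta+h$. So joined components are $p$-close. The remaining components are short, and we pair them with empty strings.
\end{proof}

\begin{lemma}\label{lem:chains}
Let $\pi\in\Irr(G_n)$ and $\pi'\in\Irr(G_{n-p})$ be $p$-relevant and of Speh type. There are strings $I_i^j$, for $1\le i\le u$ and $0\le j\le p$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For each $i$, the strings $I_i^j$ and $I_i^{j+1}$ are $1$-close, and all the $I_i^j$ lie in one set $\{\nu^x\delta_i:x\in\frac12\Z\}$.
\item The product $\Sp(I_1^j)\times\dots\times\Sp(I_u^j)$ has rank $n-j$. It is $\pi$ for $j=0$ and $\pi'$ for $j=p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a pair $[\alpha,\beta]_\delta$, $[\alpha',\beta']_\delta$ from Lemma~\ref{lem:pairing}, and put $m=m_\delta$. Let $I^j=[\alpha_j,\beta_j]_\delta$, where
$$\alpha_j=\min\Big(\alpha+\frac{jm}2,\ \alpha'+\frac{(p-j)m}2\Big),\qquad\beta_j=\max\Big(\beta-\frac{jm}2,\ \beta'-\frac{(p-j)m}2\Big).$$
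These numbers lie in $\alpha+\frac{jm}2+\Z$, and they change by at most $\frac m2$ at each step. So we have a chain as in (a) that joins the two given strings.

The cardinality $\max(0,\beta_j-\alpha_j+1)$ is a convex function of $j$. Hence so is the total rank $n_j$ of the $j$-th strings of all the chains. Since $n_0=n$ and $n_p=n-p$, we have $n_j\le n-j$. For each $j$, add $n-j-n_j$ chains whose $j$-th term is $\{\one_1\}$ and whose other terms are empty.
\end{proof}

\subsection{Strings in general position}

\begin{lemma}\label{lem:heredity}
Let $I$ and $I'$ be $1$-close. Let $\pi$ and $\pi'$ be irreducible, and suppose that each is separated from both $\Sp(I)$ and $\Sp(I')$. If $B_0(\pi,\pi')\ne0$, then $B_0(\Sp(I)\times\pi,\Sp(I')\times\pi')\ne0$.
\end{lemma}

\begin{proof}
Write $I=[\alpha,\beta]_\delta$ and $I'=[\alpha',\beta']_\delta$ as in Definition~\ref{def:close}, and put $m=m_\delta$. Let $I^+$ be the part of $I$ with indices greater than $\beta'-\frac m2$, and let $I^-=I\smallsetminus I^+$. Let $J$ be the part of $I'$ with indices less than $\alpha+\frac m2$. Closeness implies that $I^+$ and $J$ have at most $m$ elements, and that $I'\smallsetminus J=\nu^{e/2}I^-$. By Proposition~\ref{prop:whittaker}, both $\Sp(I^+)$ and the contragredient $\sigma$ of $\Sp(J)$ are nondegenerate.

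The representation $Y=\Sp(J)\times\pi'$ is irreducible by (L4). Lemma~\ref{lem:duality} and Corollary~\ref{cor:removal}(i) give
$$B_0(\pi,Y)\simeq B_0(\sigma\times\wt\pi',\wt\pi)\simeq\Wh(\sigma)\otimes B_0(\pi,\pi')\ne0 .$$
So $Y$ is a quotient of some $\cR_c\pi$. By (L2) and (L4), $\Sp(I')\times\pi'$ is an irreducible quotient of $\nu^{e/2}\Sp(I^-)\times Y$. The members of $\nu^{e/2}I^+$ have indices greater than $\beta'$, so their ends are not in its supercuspidal support. Lemma~\ref{lem:extend} now applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}(ii)}
Let $R=\C[t,t^{-1}]$, and let $\chi(g)=t^{\mathrm{val}(\Nrd g)}$ be the universal unramified character. With the strings of Lemma~\ref{lem:chains}, form the $R[G_{n-j}]$-modules
$$\Pi^j=\chi\Sp(I_1^j)\times\chi^2\Sp(I_2^j)\times\dots\times\chi^u\Sp(I_u^j)\qquad(0\le j\le p).$$
They are free and admissible over $R$. Write $\Pi_z^j$ for the specialization at $t=z$. Then $\Pi_1^0=\pi$ and $\Pi_1^p=\pi'$.

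For $z$ outside a countable set $\Sigma$, any two factors with different indices $i$ are separated. For such $z$, all the $\Pi_z^j$ are irreducible by (L4). Starting from $B_0(\one_0,\one_0)=\C$ and applying Lemma~\ref{lem:heredity} $u$ times, we get
\begin{equation}\label{eq:generic}
B_0(\Pi_z^j,\Pi_z^{j+1})\ne0\qquad(z\notin\Sigma,\ 0\le j<p).
\end{equation}

Fix $j<p$, and put $a=n-j$. Let $\Pi=\Pi^j$, let $\Pi'$ be the smooth $R$-dual of $\Pi^{j+1}$, and let $\mathcal M=(\Pi\otimes_R\Pi')_{G_{a-1}}$. We claim that $\mathcal M$ is finitely generated over $R$.

By Proposition~\ref{prop:filtration}(i), the restriction of $\Pi=\Pi\times\one_0$ to $G_{a-1}$ has layers $\Pi^{[k]}\times\ind_{N_{k-1}}^{G_{k-1}}\psi$ for $1\le k\le a$. By \eqref{eq:frob}, $\mathcal M$ thus has a finite filtration whose layers are quotients of the modules
$$\big(\Pi^{[k]}\otimes_R\nu^{-e/2}(\Pi')^{[k-1]}\big)_{G_{a-k}}.$$
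By Corollary~\ref{cor:leibniz}, each tensor factor has a finite filtration whose layers are products of representations of finite length twisted by powers of $\chi$. So both factors are admissible over $R$ and lie in finitely many Bernstein components. Choose a compact open subgroup $K$ whose fixed vectors generate the first factor. The displayed module is then a quotient of the tensor product of the two modules of $K$-fixed vectors. This proves the claim.

The fibre of $\mathcal M$ at $z$ is the space in \eqref{eq:generic}. Infinitely many fibres are nonzero, so $\mathcal M$ is not a torsion module, and $\Hom_R(\mathcal M,R)\ne0$. This gives a nonzero $R[G_{a-1}]$-linear map $T_j\colon\Pi^j\to\Pi^{j+1}$. Its specialization is nonzero for all but finitely many $z$, and it is then surjective if $z\notin\Sigma$.

Consequently, $T=T_{p-1}\circ\dots\circ T_0\colon\Pi^0\to\Pi^p$ is nonzero. Since $\Pi^p$ is free over $R$, there is a largest $l\geq0$ with $T(\Pi^0)\subseteq(t-1)^l\Pi^p$. The specialization of $(t-1)^{-l}T$ at $t=1$ is a nonzero element of $\Hom_{G_{n-p}}(\pi,\pi')$. \qed

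\section{Arthur parameters}\label{sec:arthur}

We now deduce Corollary~\ref{cor:C}. Let $\delta$ be a unitary discrete series. The set of the $\nu^j\delta$ with $j=\frac{1-k}2,\dots,\frac{k-1}2$ splits, according to the class of $j$ modulo $s_\delta$, into strings. Their centres have exponents of absolute value at most $\frac{s_\delta-1}2$, and the strings are permuted by $j\mapsto-j$. The product of the corresponding representations $\Sp(I)$, over all summands of $\Psi$, is therefore irreducible and unitary by \S\ref{ss:strings}. By (L2) it is $\pi_\Psi$. So Theorem~\ref{thm:A} applies, and it remains to translate relevance.

Fix a unitary $\delta$. For $l\ge1$, let $d_\Psi(l)$ be the number of summands $\varphi_\delta\boxtimes S_k$ of $\Psi$ with $k\ge l$ and $k\equiv l\pmod2$. For $x\in\frac12\Z$, we have
$$f_{\pi_\Psi}(\nu^x\delta)=d_\Psi(2|x|+1),\qquad f_{\pi_\Psi}\er p(\nu^x\delta)=d_\Psi(2|x|+1+pe),$$
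and both functions vanish at $\nu^x\delta$ for other real $x$. Hence $\pi_\Psi$ and $\pi_{\Psi'}$ are $p$-relevant if and only if, for every unitary $\delta$,
\begin{equation}\label{eq:arthur}
d_\Psi(l+pe)\le d_{\Psi'}(l)\quad\text{and}\quad d_{\Psi'}(l+pe)\le d_\Psi(l)\qquad(l\ge1).
\end{equation}

A pair of decompositions as in Corollary~\ref{cor:C} clearly implies \eqref{eq:arthur}. Conversely, assume \eqref{eq:arthur}, and fix $\delta$ and a parity. List the integers $k$ of that parity attached to $\delta$ in $\Psi$ as $k_1\ge k_2\ge\cdots$. List the integers $k'$ attached to $\delta$ in $\Psi'$ for which $k'+pe$ has that parity as $k_1'\ge k_2'\ge\cdots$. Make the two lists equally long by appending $0$ or $-1$, as the parity requires.

If $k_i>pe$, then \eqref{eq:arthur} with $l=k_i-pe$ gives $k_i'\ge k_i-pe$. If $k_i\le pe$, the same inequality holds, because $k'_i\ge-1$ and $k'_i\equiv k_i-pe\pmod 2$. By symmetry, $|k_i-k_i'|\le pe$ for all $i$. This gives the required decompositions. \qed

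\end{document}
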